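\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[proposition]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\TOP}{TOP}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Homeo}{Homeo}
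\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\hopf}{hopf}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}
\title{Exotic diffeomorphisms of aspherical 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that topological rigidity of an aspherical 4-manifold forces it to have an exotic diffeomorphism. Let $M$ be a compact, orientable, aspherical, smooth 4-manifold whose fundamental group satisfies the Farrell--Jones conjecture. If $M$ is closed, assume that the centre of this group is realised by loops of diffeomorphisms, as it is when $\chi(M)\neq0$. Then the theta graph diffeomorphism, implanted in a ball in $M$, is topologically but not smoothly isotopic to the identity. With no hypothesis on the fundamental group, we obtain a smooth pseudo-isotopy of $M$ that is trivial topologically and stably, but not smoothly. The obstruction comes from a homomorphism $\pi_5(\TOP(4)/\OO(4))\to\Z/2$, which we evaluate using the Casson invariant.
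\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact, connected, smooth 4-manifold. All homeomorphisms and isotopies of $M$ will be the identity near $\partial M$. A diffeomorphism is \emph{exotic} if it is isotopic to the identity topologically but not smoothly. A \emph{pseudo-isotopy} is a homeomorphism or diffeomorphism of $M\times[0,1]$ that fixes $M\times\{0\}$ and $\partial M\times[0,1]$ pointwise. It is \emph{trivial} if it is isotopic to the identity through pseudo-isotopies.

For simply-connected $M$, every smooth pseudo-isotopy is topologically trivial, and becomes smoothly trivial after stabilising with copies of $S^2\times S^2$. These are theorems of Perron~\cite{Per} and Quinn~\cite{Qui}, with Quinn's proofs completed by Gabai, Gay, Hartman, Krushkal and Powell~\cite{GGHKP}. In this article we study one diffeomorphism of $D^4$, to which both theorems apply, and show that it remains smoothly nontrivial when implanted in aspherical 4-manifolds.

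Let $W$ be a compact contractible smooth 4-manifold with $W\times[0,1]\cong D^5$. Its double is $S^4$, and exchanging the two halves is an involution $\tau_W$ of $S^4$, first considered by Mazur~\cite{Maz}. We can arrange that $\tau_W$ agrees with a linear reflection near a fixed point. Composing with that reflection gives a diffeomorphism $\theta_W$ of $D^4$. Write $\theta:=\theta_W$ when $W$ is a Mazur manifold with boundary the Brieskorn sphere $\Sigma(2,5,7)$~\cite{AK}. The Casson invariant of this sphere is $\lambda=\pm2$~\cite{NW}. We will see in Section~\ref{sec:DRC} that $\theta$ is isotopic to Watanabe's theta graph diffeomorphism.

Let $\theta_M$ be obtained by implanting $\theta$ in a ball in $M$. The Alexander trick gives a topological isotopy from the identity to $\theta_M$, which we call the \emph{Alexander isotopy}.

\subsection{Exotic diffeomorphisms}
Here is our main result.

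\begin{theorem}\label{thm:main}
Let $M$ be a compact, connected, orientable, aspherical, smooth 4-manifold satisfying the following conditions.
\begin{enumerate}
\item[(R)] Every homotopy equivalence $M\times D^2\to M\times D^2$ that restricts to a homeomorphism of the boundary is homotopic rel.\ boundary to a homeomorphism.
\item[(C)] Either $\partial M\neq\emptyset$, or every central element of $\pi_1(M)$ is the trace of a loop of diffeomorphisms.
\end{enumerate}
Then $\theta_M$ is exotic.
\end{theorem}

Condition (R) is an instance of the Borel conjecture in dimension six. It holds if $\pi_1(M)$ satisfies the Farrell--Jones conjecture in $K$- and $L$-theory, as hyperbolic groups, CAT(0) groups and surface-by-surface groups do~\cite{BL12,Luck}. Condition (C) holds for closed $M$ if $\chi(M)\neq0$, since then the centre is trivial~\cite{Got}. It also holds if $M$ has nonpositive sectional curvature, since then the centre comes from an isometric torus action~\cite{LY}. This gives the next result.

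\begin{corollary}\label{cor:examples}
Each of the following orientable, aspherical, smooth 4-manifolds has an exotic diffeomorphism supported in a ball.
\begin{enumerate}[(i)]
\item Closed Riemannian manifolds of nonpositive sectional curvature. These include $T^4$, real and complex hyperbolic manifolds, and the fake projective planes.
\item Closed manifolds whose fundamental group is hyperbolic, or is CAT(0) with $\chi(M)\neq0$.
\item Surface bundles over surfaces, with base and fibre of genus at least two.
\item Compact manifolds with nonempty boundary whose fundamental group satisfies the Farrell--Jones conjecture.
\end{enumerate}
In (ii)--(iv) the smooth structure is arbitrary.
\end{corollary}

\begin{remark}
Exotic diffeomorphisms were first found by Ruberman~\cite{Rub}, using gauge theory. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz~\cite{KLMM} recently constructed some closed aspherical 4-manifolds that have them, starting from Dehn twists along Seifert fibred 3-manifolds. Budney--Gabai~\cite{BG} and Niu~\cite{Niu} found many diffeomorphisms of aspherical 4-manifolds that are homotopic but not isotopic to the identity. Those are topologically nontrivial too, so they are not exotic.

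For $S^4$, Gabai, Gay and Hartman~\cite{GGH} announced that the theta graph diffeomorphism is exotic, deferring the proof to a sequel. Kang, Park and Taniguchi~\cite{KPT} used Seiberg--Witten theory to find an exotic diffeomorphism of every $\Z/2$-homology 4-sphere. Their invariant vanishes on $\theta$. Our proof is independent of both works and uses no gauge theory.
\end{remark}

\subsection{Pseudo-isotopies}
Every diffeomorphism of $D^4$ is smoothly pseudo-isotopic to the identity. Choose a pseudo-isotopy $F$ ending at $\theta$, and implant it in $M$ to obtain $F_M$. This is topologically trivial by the Alexander trick, and stably smoothly trivial by \cite[Theorem~1.1]{GGHKP} applied to $D^4$. For pseudo-isotopies we need neither (R) nor (C).

\begin{theorem}\label{thm:PI}
For every compact, connected, orientable, aspherical, smooth 4-manifold $M$, the pseudo-isotopy $F_M$ is not smoothly trivial.
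\end{theorem}

\subsection{The obstruction}
Quinn proved that $\pi_4(\TOP(4)/\OO(4))=0$; see \cite[Theorem~1.3]{GGHKP}. Our obstruction lies in the next homotopy group. Smoothing theory associates to a diffeomorphism $f$ of $D^4$ a class $m(f)\in\pi_5(\TOP(4)/\OO(4))$, recalled in Section~\ref{sec:Casson}.

\begin{theorem}\label{thm:kappa}
There is a homomorphism $\kappa\colon\pi_5(\TOP(4)/\OO(4))\to\Z/2$ such that $\kappa(m(\theta_W))=\lambda(\partial W)/2 \bmod 2$. In particular $\kappa(m(\theta))=1$.
\end{theorem}

A smooth isotopy from $\theta_M$ to the identity, combined with the Alexander isotopy, would give a loop of homeomorphisms of $M$ whose derivative has $\kappa=1$. Such loops do exist on sufficiently stabilised manifolds, by Quinn's theorem. The main point of this article is to exclude them on aspherical manifolds.

To do so we let the derivative act on pairs of distinct points in each tangent space. When $M$ is aspherical this action can be undone, by moving the two points far apart in the universal cover. Condition (R) says that the derivative itself can be undone after multiplying by $\R^2$. We show that these two trivialisations are compatible. A count of double points, whose parity is controlled by the Wu formula, then forces $\kappa=0$.

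\begin{remark}
Several ideas are borrowed. We evaluate $\kappa$ using Kontsevich's theta invariant, identified with the Casson invariant by Kuperberg--Thurston and Lescop~\cite{KT,Les}, and studied for 5-dimensional fibres by Watanabe~\cite{Wat}. Lin and Xie~\cite{LX} showed that Kontsevich's rational invariants depend only on formal smooth structures. The use of a reflection to define $\kappa$ is suggested by Weiss's orthogonal calculus~\cite{Wei}. Section~\ref{sec:loops} is a homotopy-theoretic substitute for the use of the sphere at infinity by Farrell and Hsiang~\cite{FH}.
\end{remark}

\subsection*{Organisation}
Section~\ref{sec:odd} sets up notation and proves the parity lemma. Section~\ref{sec:kappa} defines $\kappa$ and relates it to sections over a 4-manifold, and Section~\ref{sec:Casson} evaluates it on $\theta_W$. Section~\ref{sec:loops} analyses loops of homeomorphisms of aspherical manifolds. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:PI}. Section~\ref{sec:DRC} discusses Quinn's disc replacement criterion and the cases that remain open.

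\section{Odd maps and a parity lemma}\label{sec:odd}

\subsection{The spaces involved}
Let $V$ be a finite-dimensional inner product space. Let $\TOP(V)$ be the group of homeomorphisms of $V$ fixing $0$. Put $F(V):=\TOP(V)/\GL(V)$ and $F_d:=F(\R^d)\simeq\TOP(d)/\OO(d)$. We use the following facts.
\begin{enumerate}
\item[(F1)] The map $F_4\to\TOP/\OO$ is 5-connected~\cite[Theorem~8.7A]{FQ}, \cite{GGHKP}. Thus $\pi_3(F_4)=\Z/2$, and $\pi_i(F_4)=0$ for the other $i\leq4$.
\item[(F2)] For $d\geq5$ the map $F_d\to F_{d+1}$ is $(d+2)$-connected, by smoothing theory and Cerf's theorem~\cite{KS,BL74,Cerf}. Also $\pi_5(\TOP/\OO)=\pi_6(\TOP/\OO)=0$.
\end{enumerate}

An \emph{odd map} of $V$ is a continuous map $u\colon V\to V$ with $u(-v)=-u(v)$ and $u^{-1}(0)=\{0\}$. Let $A(V)$ be the space of odd maps. Define
\[c\colon\TOP(V)\to A(V),\qquad c(g)(v)=\tfrac12\big(g(v)-g(-v)\big).\]
This map fixes linear maps and commutes with the stabilisation $g\mapsto g\times\Id$. Writing $\fib$ for the homotopy fibre over the identity, define
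\begin{align*}
P^{\lin}(V)&:=\fib\big(\GL(V)\to\GL(V\oplus\R^2)\big),\\
P^{\tp}(V)&:=\fib\big(\TOP(V)\to\TOP(V\oplus\R^2)\big),\\
P^{\odd}(V)&:=\fib\big(A(V)\to A(V\oplus\R^2)\big).
\end{align*}
Let $E(V)$ be the space of antipode-preserving maps from the unit circle of $\R^2$ to $(V\oplus\R^2)\sm\{0\}$. Restriction to this circle gives the last map in the sequence
\[P^{\lin}(V)\to P^{\tp}(V)\xrightarrow{\ c\ }P^{\odd}(V)\to\Omega E(V).\]
Finally, put
\[\Phi^{\tp}(V):=\fib(P^{\tp}\to\Omega E),\quad \Phi^{\odd}(V):=\fib(P^{\odd}\to\Omega E),\quad T(V):=\fib(P^{\lin}\to P^{\tp}).\]

The group $\OO(V)$ acts on all these based spaces by conjugation. So they can be formed fibrewise for a vector bundle $V$ over a compact manifold. We write $\Gamma$ for the space of sections that equal the base point near the boundary. If $\Psi$ is one of these constructions, a chart in a 4-manifold $M$ gives a map $\pi_5\Psi(\R^4)\to\pi_1\Gamma(\Psi(TM))$. We call the classes in its image \emph{local}.

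Let $r$ be the reflection of $\R^5$ with fixed set $\R^4$.

\begin{lemma}\label{lem:conn}
\begin{enumerate}[(a)]
\item The map $\Omega\Phi^{\tp}(\R^d)\to T(\R^d)$ is $(2d-3)$-connected for $d=4,5$.
\item The space $\Phi^{\tp}(\R^4)$ is 4-connected, and the map $\Phi^{\tp}(\R^4)\to\TOP(4)\to F_4$ is an isomorphism on $\pi_5$. The space $\Phi^{\tp}(\R^5)$ is 6-connected.
\item Stabilisation and restriction to the fixed hyperplane give inverse weak equivalences $\Phi^{\tp}(\R^4)\simeq\Phi^{\tp}(\R^5)^r$ and $T(\R^4)\simeq T(\R^5)^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Haefliger--Hirsch~\cite{HH}, the inclusion of the Stiefel manifold $\OO(d+2)/\OO(d)$ in $E(\R^d)$ is $(2d-1)$-connected. So $D:=\fib(P^{\lin}\to\Omega E)$ is $(2d-3)$-connected. The fibre sequence $T\to D\to\Phi^{\tp}$ gives (a).

The space $\Phi^{\tp}(\R^d)$ is connected, since $P^{\tp}(\R^d)$ is connected and $E(\R^d)$ is 2-connected. We have $\pi_iT(\R^d)=\pi_{i+2}(F_{d+2},F_d)$. Hence (b) follows from (a), (F1) and (F2).

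For (c), a homeomorphism that commutes with a reflection and preserves its two sides is the same as a homeomorphism of a half-space. Restriction to the boundary hyperplane is a split surjection of groups. Its kernel is contractible: translate a homeomorphism a distance $s$ into the half-space, extend it by the identity, and let $s\to\infty$. So the centraliser of $r$ in $\TOP(\R^5)$ is equivalent to $\TOP(\R^4)\times\{1,r\}$. The same holds after adding $\R^2$, and for $\GL$. The factors $\{1,r\}$ cancel in the homotopy fibres, and $E(\R^5)^r=E(\R^4)$.
\end{proof}

Evaluating at the first basis vector gives maps from $\TOP(5)$ and $A(\R^5)$ to $\R^5\sm\{0\}\simeq S^4$. They are compatible with $c$ up to homotopy, through $g(v)-g(-tv)$ for $t\in[0,1]$. Let $\hopf$ denote the resulting Hopf invariant on $\pi_7$ of $\TOP(5)$, of $A(\R^5)$, or of any space mapping to one of these.

\subsection{The double point manifold}
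For a based space $Z$, let $Z^{\mathrm{st}}:=\Omega^\infty\Sigma^\infty Z$ and $D_2Z:=(Z\wedge Z)_{h\Sigma_2}$. The James--Hopf invariant, or equivalently the second stage of the Goodwillie tower of the identity, gives a natural map
\[j\colon\fib(Z\to Z^{\mathrm{st}})\to\Omega\,(D_2Z)^{\mathrm{st}}.\]
For $Z=S^4$ it is an isomorphism on $\pi_7\cong\Z$. A generator of this group maps to $\pm[\iota,\iota]\in\pi_7(S^4)$, which has Hopf invariant $\pm2$. See \cite{Mil,Goo}.

Let $Y$ be a compact oriented 7-manifold, let $V$ be a vector bundle of rank 5 over $Y$, and let $u\in\Gamma(\Phi^{\odd}(V))$. We associate an integer $n(u)$ to $u$.

We may replace odd maps by antipode-preserving self-maps of unit spheres, with stabilisation becoming the join with $S^1$. Restriction to $S^1$ is a fibration. So up to weak equivalence, a point of $\Phi^{\odd}$ is a path of antipode-preserving self-maps of $S(V)*S^1$ that fix $S^1$ pointwise, running from a join $\varphi*\Id$ to the identity.

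Take $v\in S(V)$. Restrict such a map to the disc $v*S^1$, and collapse the same disc in the target. This gives a point of $\Omega^2\Sigma^2(S(V),v)$. The identity gives the base point, and $\varphi*\Id$ gives the image of $\varphi(v)\in S(V)$. The construction commutes with $v\mapsto-v$.

Let $L$ be the tautological line bundle over the projective bundle $\mathbb{P}(V)$, and let $\mathcal{T}$ be the vertical tangent bundle, so that $\mathcal{T}\oplus\R\cong V\otimes L$. The based spheres $(S(V),v)$ form the fibrewise one-point compactification $S^{\mathcal{T}}$. We have therefore obtained a section of $\fib(S^{\mathcal T}\to(S^{\mathcal T})^{\mathrm{st}})$ over $\mathbb{P}(V)$, to which we apply $j$ fibrewise.

The space $D_2S^{\mathcal T}$ is the fibrewise Thom space of $\mathcal{T}\oplus(\mathcal{T}\otimes L')$ over $\RP^\infty$, where $L'$ is the tautological line bundle. The Pontryagin--Thom construction now gives a closed manifold $Q$ of dimension $7+4+1-8=4$, well-defined up to bordism. It comes with a map to $\mathbb{P}(V)\times\RP^\infty$ and a stable isomorphism
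\begin{equation}\label{eq:TQ}
TQ\cong TY-\mathcal{T}\otimes L'\cong TY+L'-V\otimes L\otimes L'.
\end{equation}
Since $\mathcal{T}$ has even rank, the orientation of $Y$ identifies the orientation sheaf of $Q$ with that of $\mathcal{T}$. So we can evaluate the twisted Euler class, and we define
\[n(u):=\langle e(\mathcal{T}),[Q]\rangle\in\Z.\]
This integer depends only on the homotopy class of $u$. It is unchanged by enlarging $Y$ and extending $u$ by the base point, and it is multiplicative under finite covers of $Y$.

If $Y=D^7$, then $e(\mathcal{T})$ is dual to a point of $\RP^4$, because $\chi(\RP^4)=1$. So $n(u)$ is the degree of $j$ at a single vector $v$, and
\begin{equation}\label{eq:hopf-n}
\hopf(u)=\pm2n(u)\qquad\text{for }u\in\pi_7\Phi^{\odd}(\R^5).
\end{equation}

\begin{lemma}[Parity Lemma]\label{lem:parity}
Let $Y=M\times B$, where $M$ is a compact oriented 4-manifold and $B$ is a compact parallelisable 3-manifold. Let $V=TM\oplus\sigma$, where $\sigma$ is a line bundle over $B$ with $w_1(\sigma)^2=0$. Then $n(u)$ is even for every $u\in\Gamma(\Phi^{\odd}(V))$.
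\end{lemma}

\begin{proof}
We work in $H^*(Q;\Z/2)$. Write $w_i$ for the pullback of $w_i(M)$. As $M$ is an orientable 4-manifold, $w_1=0$, $w_3=\Sq^1w_2=0$ and $w_4=w_2^2$. Put
\[a:=w_1(L),\qquad b:=w_1(L'),\qquad y:=a+b+w_1(\sigma).\]
Then $y^2=(a+b)^2$, and $w(TM\otimes L\otimes L')=w(M)+y^4+w_2y^2$. By \eqref{eq:TQ},
\[w(Q)=(1+y^4+w_2y^2)\,\frac{1+b}{1+y}.\]
So the Wu classes of $Q$ are $v_1=b+y$ and $v_2=b^2+by$, and $w_4(Q)=w_2y^2+by^3$.

Applying $\Sq^1x=v_1x$ to $x=y^3$ and to $x=w_2y$ gives $by^3=0$ and $w_2by=0$. Applying $x^2=v_2x$ to $x=y^2$ and to $x=w_2$ then gives
\[y^4=b^2y^2,\qquad w_2^2=w_2b^2.\]
The identity $w_4(Q)=v_2^2$ now reads $w_2y^2=b^4+y^4=a^4$. The reduction of $e(\mathcal{T})$ mod 2 is
\[w_4(V\otimes L)=a^4+w_2a^2+w_4=(a^4+w_2y^2)+(w_2b^2+w_2^2)=0.\qedhere\]
\end{proof}

\section{The homomorphism $\kappa$}\label{sec:kappa}

Let $\sigma$ be the sign representation of $\Z/2$, and let $S^{k+2\sigma}$ be the one-point compactification of $\R^k\oplus\sigma\oplus\sigma$. Let $\Z/2$ act on $\Phi^{\tp}(\R^5)$ through $r$.

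A class $x\in\pi_5(F_4)=\pi_5\Phi^{\tp}(\R^4)$ gives a map from $S^5$ to the fixed set $\Phi^{\tp}(\R^5)^r$. The sphere $S^{5+2\sigma}$ is obtained from $S^5$ by attaching free cells of dimensions 6 and 7. As $\Phi^{\tp}(\R^5)$ is 6-connected, our map extends to a based equivariant map
\[\wh x\colon S^{5+2\sigma}\to\Phi^{\tp}(\R^5).\]
Forgetting the action, $\wh x$ has a Hopf invariant.

\begin{proposition}\label{prop:doubling}
The integer $\hopf(\wh x)$ is divisible by 4. Suppose there is a compact orientable 4-manifold $M$ such that the local class of $x$ in $\pi_1\Gamma(\Phi^{\odd}(TM))$ is zero. Then $\hopf(\wh x)$ is divisible by 8.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{eq:hopf-n} and Lemma~\ref{lem:parity}, with $Y=D^4\times D^3$.

For the second, apply $c$ and use a chart in $M$ to view $\wh x$ as an equivariant map
\[u\colon S^{1+2\sigma}\to\Gamma\big(\Phi^{\odd}(TM\oplus\sigma)\big).\]
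Regarded as a section over $M\times S^3$, it has $2n(u)=\pm\hopf(\wh x)$. By hypothesis, the restriction of $u$ to the fixed circle is null-homotopic through fixed points. So after an equivariant homotopy, $u$ is constant on a neighbourhood of that circle.

The complement of this neighbourhood is a solid torus, on which $\Z/2$ acts freely and preserves the orientation. The quotient $B$ is a solid torus, and $\sigma$ descends to a line bundle over $B$ with $w_1(\sigma)^2=0$. Hence $u$ is pulled back from a section $u'$ over $M\times B$, and $n(u)=2n(u')$. By Lemma~\ref{lem:parity}, $n(u')$ is even.
\end{proof}

Define
\[\kappa(x):=\tfrac14\hopf(\wh x)\bmod 2.\]
Extensions can be added and subtracted using a coordinate of $S^5$. The difference of two extensions of $x$ is an extension of $0$, so its Hopf invariant is divisible by 8, by Proposition~\ref{prop:doubling} with $M=D^4$. Thus $\kappa$ is a well-defined homomorphism.

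Next we show that $\kappa$ survives in the space of formal smooth structures on any orientable 4-manifold.

\begin{proposition}\label{prop:KS}
Let $M$ be a compact orientable 4-manifold. If $x\in\pi_5(F_4)$ has trivial local class in $\pi_1\Gamma(F(TM))$, then $\kappa(x)=0$.
\end{proposition}

\begin{proof}
Consider the fibrewise Postnikov tower of the universal $F_4$-bundle over $B\SO(4)$, with its base section. By (F1), the first nontrivial stage is $B\SO(4)\times K(\Z/2,3)$, and the next has fibre $K(\pi_5F_4,5)$. Applying $\kappa$ to the $k$-invariant gives a class
\[k\in H^6\big(B\SO(4)\times K(\Z/2,3),B\SO(4);\Z/2\big).\]
It is a linear combination of $\iota^2$, $\Sq^2\Sq^1\iota$, $w_2\Sq^1\iota$ and $w_3\iota$.

A null-homotopy of the local class is a section over $M\times D^2$. Its projection to the first stage is a class in $H^3(M\times D^2,\partial;\Z/2)$, which is the double suspension of some $z\in H^1(M,\partial M;\Z/2)$. By obstruction theory, $\kappa(x)$ is the value of $k$ on this class. So it is a linear combination of $z^4$, $w_2z^2$ and $w_3z$, evaluated on $[M,\partial M]$. These all vanish, since $w_2z^2=\Sq^2(z^2)=z^4=\Sq^1(z^3)=0$ and $w_3=0$.
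\end{proof}

\section{Reflections of the 4-sphere and the Casson invariant}\label{sec:Casson}

In this section we prove the formula in Theorem~\ref{thm:kappa}. We obtain an equivariant extension of $m(\theta_W)$ from the action of $\OO(2)$ on $W\times D^2$. We then compute its Hopf invariant by localising to the fixed set of the circle.

\subsection{The comparison map}
Let $g$ be a diffeomorphism of $\R^d$ with $g-\Id$ bounded. For $x\in\R^d$ and $t\in[0,\infty]$, define $g_{x,t}\in\TOP(d)$ by
\[g_{x,t}(y):=\frac{g(x+ty)-g(x)}{t},\qquad g_{x,0}:=Dg_x,\qquad g_{x,\infty}:=\Id.\]
This is continuous in $(x,t)$. Let $\HH\cong D^{d+1}$ be the one-point compactification of $\R^d\times[0,\infty)$. If $g$ has compact support, we obtain a map $(\HH,\partial\HH)\to(\TOP(d),\GL_d)$. Its class is $m(g)\in\pi_{d+1}(F_d)$.

For $t\geq1$, the map $g_{x,t}$ is the Alexander isotopy $y\mapsto g(ty)/t$, recentred at the point $x/t$. So $m(g)$ is the topological derivative of the Alexander isotopy, together with the linearisation of $g$.

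Let $\mathcal{C}_d$ be the group of compactly supported diffeomorphisms $G$ of $\R^{d+1}_+=\R^d\times[0,\infty)$ that are a product $g\times\Id$ near the boundary. Extend $G$ by $g\times\Id$ to a diffeomorphism $\overline G$ of $\R^{d+1}$. For each $x\in\R^d$, the family
\[(t,s)\longmapsto\overline G_{(x,s),t}\times\Id_{\R},\qquad (t,s)\in[0,\infty]\times[-\infty,\infty],\]
is a point of $T(\R^d)$. Indeed, it is linear for $t=0$, it is the stabilisation of $g_{x,t}$ for $s=-\infty$, and it is the identity if $t=\infty$ or $s=\infty$. This defines an $\OO(d)$-equivariant map
\[m\colon\mathcal{C}_d\to\Omega^dT(\R^d).\]

The group $\pi_7P^{\lin}(\R^5)=\pi_8(\OO(7)/\OO(5))$ is finite. By Lemma~\ref{lem:conn}(a), every class in $\pi_6T(\R^5)$ lifts to $\pi_7P^{\tp}(\R^5)$. All lifts have the same Hopf invariant, so $\hopf$ is defined on $\pi_6T(\R^5)$.

\subsection{An action of $\OO(2)$}
Put $\Sigma:=\partial W$. Choose a smooth function $\phi\colon W\to[0,\infty)$ with regular zero set $\Sigma$, and let
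\[W_j:=\{(w,z)\in W\times\R^j : |z|^2\leq\phi(w)\}.\]
This is $W\times D^j$ with rounded corners, and $\OO(j)$ acts on it. Choose $\phi$ so that, near a point $p\in\Sigma$, the pair $(W,\phi)$ is identified with $(D^4,1-|w|^2)$. Then $W_j$ is identified equivariantly with $D^{4+j}$ near $p$.

By the disc theorem, this identification extends to a diffeomorphism $W_1\cong D^5$. The manifold $W_2$ is obtained from $W_1$ by the same construction, with the function $\phi-z_1^2$. That construction is independent of the function up to rescaling the new coordinate. So we obtain a diffeomorphism $W_2\cong D^6$ under which $z_2\mapsto-z_2$ is linear.

Remove $p$ and invert. Using uniqueness of equivariant collars, we obtain an action $\rho$ of $\OO(2)$ on $\R^6_+$ with the following properties.
\begin{itemize}
\item Outside a compact set it is the linear action $R$ on the coordinates $x_4,x_5$, and near the boundary it is a product.
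\item The element $\operatorname{diag}(1,-1)$ acts by $r$, and $-1$ acts on $\R^4$ by $\tau_W$.
\item The circle acts freely away from its fixed set $W\sm\{p\}$.
\end{itemize}
For an angle $\alpha$, let $G_\alpha:=\rho_\alpha R_\alpha^{-1}\in\mathcal{C}_5$. Then $rG_\alpha r=G_{-\alpha}$, and $G_\pi$ restricts to $\theta_W$ on $\R^4$. Hence $m(G)$ is an equivariant map
\[S^{4+2\sigma}=S^\sigma\wedge S^{4+\sigma}\longrightarrow T(\R^5).\]
Under Lemma~\ref{lem:conn}(c), its restriction to the fixed sphere maps to $m(\theta_W)\in\pi_5(F_4)$. By Lemma~\ref{lem:conn}(a), applied to the fixed set and to the underlying space, $m(G)$ lifts equivariantly to $\Omega\Phi^{\tp}(\R^5)$. Therefore
\begin{equation}\label{eq:kappa-G}
\kappa(m(\theta_W))=\tfrac14\hopf(m(G))\bmod2.
\end{equation}

Call a trivialisation of $T\R^6_+$ \emph{admissible} if it is standard outside a compact set and has the form $\tau\oplus1$ along the boundary, where $\tau$ trivialises $T\R^5$.

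\begin{lemma}\label{lem:framing}
There is an admissible trivialisation that intertwines the circle actions $\rho$ and $R$. It can be chosen to be homotopic to the standard one through admissible, not necessarily equivariant, trivialisations.
\end{lemma}

\begin{proof}
The complement of a large half-ball includes into $\R^6_+$ by an equivariant homotopy equivalence, since both spaces and both fixed sets are contractible. So the standard trivialisation at infinity extends equivariantly. Reading the inward normal in this trivialisation gives a based equivariant map $\nu\colon\R^5\cup\{\infty\}\to S^5$.

On fixed sets, $\nu$ is a map $\Sigma\to S^3$. Its degree is $\pm(\chi(W)-1)=0$, by the Poincar\'e--Hopf theorem, so it is null-homotopic. The null-homotopy extends equivariantly, since the orbit space $W$ has dimension 4 and $S^5$ is 4-connected. Lifting the null-homotopy modifies the trivialisation on a collar and makes it admissible.

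Nonequivariantly, admissible trivialisations are classified by $\pi_6(S^5)=\Z/2$, and this group acts by changing the null-homotopy of $\nu$. Its generator is represented by an equivariant map, namely the suspension of $\eta\colon S^4\to S^3$ by the rotation representation. We can insert this map near a fixed point if necessary.
\end{proof}

\subsection{The theta invariant}
Let $N$ be a compact oriented manifold of dimension $3q$, with $q$ even. Suppose that $H^q(N,\partial N;\Q)=H^{q+1}(N,\partial N;\Q)=0$. Given $b\colon\partial N\to S^q$, put $\wh N:=N\cup_bS^q$. The generator of $H^q(S^q)$ extends uniquely to $\omega\in H^q(\wh N;\Q)$. Define
\[\Theta(N,b):=\langle\omega^3,[N]\rangle.\]

Let $Z$ be a manifold identified with $\R^d$ outside a compact set. Let $C(Z)$ be the usual compactification of its space of ordered pairs of distinct points, obtained by blowing up the diagonal and the point at infinity~\cite[Chapter~3]{Les}. A trivialisation $\tau$ of $TZ$ that is standard at infinity gives a map $b_\tau\colon\partial C(Z)\to S^{d-1}$, recording the direction from the first point to the second. The theorem of Kuperberg--Thurston~\cite{KT}, in the form given by Lescop~\cite[Chapter~4]{Les}, states that for a homology 3-sphere $\Sigma$,
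\begin{equation}\label{eq:KT}
\Theta\big(C(\Sigma\sm\{p\}),b_\tau\big)=6\lambda(\Sigma)+\tfrac14p_1(\tau).
\end{equation}
Here $p_1(\tau)$ is the relative Pontryagin number of a 4-manifold of signature zero bounded by $\Sigma$.

\begin{lemma}\label{lem:hopf-theta}
Let $H$ be a loop in $\mathcal{C}_5$, and let $X\to S^2$ be the boundary of the associated $\R^6_+$-bundle. Suppose the latter bundle has a fibrewise admissible trivialisation that is standard on one fibre. Let $\tau$ be the induced trivialisation on $X$, and let $N$ be the fibrewise compactified configuration space of $X$. Then $\hopf(m(H))=\pm\Theta(N,b_\tau)$.
\end{lemma}

\begin{proof}
We may assume the trivialisation is standard over the lower hemisphere. Over the upper hemisphere $D^2$, it is then a null-homotopy of the derivative of $H$ in $\Omega^5P^{\lin}(\R^5)$. So it determines a lift of $m(H)$ to $\pi_7P^{\tp}(\R^5)$. The image of this lift is a map
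\[\beta\colon S^7=\partial(D^2\times\HH)\to\TOP(5).\]
It is given by $\tau$ on $D^2\times\partial\HH$, and by $h_{x,t}$ on $\partial D^2\times\HH$, where $h$ is the boundary value of $H$.

Let $N':=D^2\times\HH\times S^4$, and define $b'(z,v):=\beta(z)(v)/|\beta(z)(v)|$ on its boundary. The map
\[(x,y)\longmapsto\big((x,|y-x|),\ (y-x)/|y-x|\big)\]
extends to a map $C(\R^5)\to\HH\times S^4$ of degree $\pm1$. Use it over the upper hemisphere, and use only its second component over the lower hemisphere. This gives a map $\wh N\to\wh{N'}$ of degree $\pm1$ that is the identity on $S^4$. So $\Theta(N,b_\tau)=\pm\Theta(N',b')$.

Now $\wh{N'}=S^4\cup e^8\cup e^{12}$, with $e^8$ attached by $z\mapsto b'(z,v)$ for a fixed $v$. If $e$ is the class dual to $e^8$, then $\omega^2=\pm\hopf(\beta)\,e$, and $\omega e$ generates $H^{12}$. Hence $\Theta(N',b')=\pm\hopf(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
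Let $\tau$ be the equivariant trivialisation of $T\R^5$ from Lemma~\ref{lem:framing}. It restricts to a trivialisation $\tau_\Sigma$ on the fixed set $\Sigma\sm\{p\}$. Since $\tau_\Sigma\oplus1$ extends over $W\sm\{p\}$, we have $p_1(\tau_\Sigma)=0$.

The circle acts through $\rho$ on $C:=C(\R^5)$, with fixed set $C_\Sigma:=C(\Sigma\sm\{p\})$. The map $b_\tau\colon\partial C\to S^4$ is equivariant for the linear action on $S^4$, whose fixed set is $S^2$. We use rational equivariant cohomology, with $H^*(BS^1)=\Q[t]$.

Let $w\in H^4_{S^1}(S^4)$ be dual to a fixed point. Then $w^2=0$, and $w$ restricts to $t$ times a generator of $H^2(S^2)$. Since $C\simeq S^4$ has dimension 10, the group $H^i(C,\partial C)$ vanishes for $i<6$. So $w$ extends uniquely to a class $\omega\in H^4_{S^1}(\wh C)$. The restriction $H^*_{S^1}(\wh C)\to H^*_{S^1}(S^4)$ is then onto, and so $\omega^3$ lifts uniquely to $H^{12}_{S^1}(C,\partial C)$.

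On $\wh C_\Sigma$, the class $\omega$ restricts to $t\omega_\Sigma+\omega'$, where $\omega_\Sigma$ is the class defining $\Theta(C_\Sigma,b_{\tau_\Sigma})$ and $\omega'\in H^4(\wh C_\Sigma)$. As $\dim C_\Sigma=6$, the class $\omega^3$ restricts to $t^3\omega_\Sigma^3$. Over the interior of $C_\Sigma$, the normal bundle is a sum of two trivial complex line bundles of weight one, so its equivariant Euler class is $\pm t^2$. The localisation formula~\cite{AB} and \eqref{eq:KT} give
\[\int_C\omega^3=\pm t\,\Theta(C_\Sigma,b_{\tau_\Sigma})=\pm6\lambda(\Sigma)\,t.\]

Now use $\rho$ to form the $\R^6_+$-bundle associated with the circle bundle $\SO(3)\to S^2$, whose Euler number is 2. The linear action $R$ extends to $\SO(3)$, so the corresponding linear bundle is trivial. Our bundle therefore has structure group $\mathcal{C}_5$, and its clutching class is twice the class of $G$. Lemma~\ref{lem:framing} provides the trivialisation required in Lemma~\ref{lem:hopf-theta}, after a homotopy. The class $\omega$ pulls back to the class defining $\Theta(N,b_\tau)$, while $t$ evaluates to $\pm2$ on $S^2$. Hence
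\[2\hopf(m(G))=\pm\Theta(N,b_\tau)=\pm12\lambda(\Sigma).\]
By \eqref{eq:kappa-G}, $\kappa(m(\theta_W))=\pm3\lambda(\Sigma)/2=\lambda(\Sigma)/2\bmod2$.
\end{proof}

\section{Loops of homeomorphisms of aspherical 4-manifolds}\label{sec:loops}

In this section $M$ is a compact, connected, orientable, aspherical, smooth 4-manifold, and $\pi:=\pi_1(M)$. Call a based loop $h=(h_z)_{z\in S^1}$ in $\Homeo(M)$ \emph{block trivial} if the homeomorphism $(x,z)\mapsto(h_z(x),z)$ of $M\times S^1$ extends to a homeomorphism of $M\times D^2$ that is the identity on $\partial M\times D^2$. The loop has a topological derivative $Dh\in\pi_1\Gamma(\TOP(TM))$, which we describe below. Our goal is the following.

\begin{theorem}\label{thm:loops}
If $h$ is block trivial, then the image of $Dh$ in $\pi_1\Gamma(F(TM))$ is the local class of some $x\in\pi_5(F_4)$ with $\kappa(x)=0$.
\end{theorem}

\subsection{Derivatives}
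We may assume that the extension of $h$ is the identity near $\partial M\times D^2$, and is a product near $M\times S^1$. Extend it radially to a homeomorphism $H$ of $M\times\R^2$.

Conjugate $H$ by the translation through $z\in\R^2$. As $z$ tends to infinity in a direction $z_0\in S^1$, this conjugate converges to $h_{z_0}\times\Id$. So we obtain a family $(H_z)_{z\in D^2}$ of homeomorphisms of $M\times\R^2$ with $H_z=h_z\times\Id$ for $z\in S^1$. These move the $\R^2$ coordinate by a uniformly bounded amount.

Let $U$ be the interior of the universal cover of $M$, a contractible manifold. Lift $h_z$ and $H_z$ to $\pi$-equivariant homeomorphisms of $U$ and $U\times\R^2$, starting from the identity. Since $U$ is contractible, there are $\pi$-equivariant continuous choices of:
\begin{itemize}
\item a path $t\mapsto\mu(x,y,t)$ from $x$ to $y$, constant if $x=y$;
\item a point $\xi(x,y)=\xi(y,x)\in U$, with $\xi(\exp_xv,\exp_x(-v))=x$ for small $v$;
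\item an isometry $\tau_{y,x}\colon T_yU\to T_xU$, equal to the identity if $x=y$.
\end{itemize}
On $U\times\R^2$ we use their products with straight lines, midpoints and the identity.

By Kister's theorem~\cite{Kis}, replacing homeomorphisms of a vector space by their germs at $0$ does not change the weak homotopy type of $\TOP(V)$. The same is true for $A(V)$, and we work with germs from now on. The derivative of an equivariant homeomorphism $g$ is the section
\[Dg(x):=\tau_{g(x),x}\circ\exp_{g(x)}^{-1}\circ g\circ\exp_x.\]
The derivatives of the $H_z$ along $U\times\{0\}$ define a class
\[DH\in\pi_2\big(\Gamma(\TOP(TM\oplus\R^2)),\Gamma(\TOP(TM))\big)=\pi_1\Gamma(P^{\tp}(TM)),\]
whose boundary is $Dh$.

\begin{proposition}\label{prop:odd-trivial}
The class $c(DH)\in\pi_1\Gamma(P^{\odd}(TM))$ is zero.
\end{proposition}

\subsection{Moving pairs of points far apart}
Let $N$ denote either $U$ or $U\times\R^2$. Let $\Delta\subseteq N\times N$ be the diagonal, and let $X$ be its complement. The group $\Pi:=\pi\times\Z/2$ acts on $N\times N$, with $\Z/2$ exchanging the factors, and it acts freely on $X$. Let $\Pi$ act on the vector bundle $\xi^*TN$, with $\Z/2$ acting by $-1$. By a \emph{section} we mean an equivariant section of this bundle that vanishes on $\Delta$.

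Since $U$ is contractible, the inclusion of a small normal sphere bundle of $\Delta$ into $X$ is a homotopy equivalence. It is an equivariant one because the actions are free. So for $N=U$ there is a section $\gamma$, vanishing only on $\Delta$, with $\gamma(\exp_xv,\exp_x(-v))=v$ for small $v$.

A section $s$ for $U$ has a \emph{stabilisation} for $U\times\R^2$, given at the pair $((x,w),(y,w'))$ by $s(x,y)\oplus\frac12(w-w')$. If $s$ vanishes only on $\Delta$, then so does its stabilisation. We write $\gamma$ also for the stabilisation of $\gamma$.

A \emph{band} for $U$ is a set $\Delta\cup K$, where $K\subseteq U\times U$ is an invariant subpolyhedron with compact quotient. A band for $U\times\R^2$ is the union of $\Delta$ with a set $\{(x,y)\in K,\ |w-w'|\leq R\}$.

\begin{lemma}\label{lem:band}
Let $(B,B_0)$ be a finite CW pair, and let $(s_b)_{b\in B}$ be a family of sections whose zeros all lie in a band $J$. Suppose that $s_b$ vanishes only on $\Delta$ for $b\in B_0$. Then there is a family $(s'_b)_{b\in B}$ of sections vanishing only on $\Delta$, which agrees with $(s_b)$ for $b\in B_0$, and also outside some larger band.
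\end{lemma}

\begin{proof}
Let $d:=\dim N$. By Poincar\'e duality, $H_i(X,X\sm J)\cong H_c^{2d-i}(J,\Delta)$. The homotopy $(p,q)\mapsto(p,\mu(q,p,t))$ moves $J$ into $\Delta$, fixing $\Delta$. It takes place in a larger band $J'$, and it is proper because $J'$ projects properly to the first factor. So the restriction $H^*_c(J',\Delta)\to H_c^*(J,\Delta)$ is zero. Dually, the map
\[H_*(X,X\sm J')\to H_*(X,X\sm J)\]
is zero. Apply the universal coefficient theorem, and then the spectral sequence of the covering $X\to X/\Pi$. For any $\Pi$-module $\mathcal{A}$, we deduce that each class in $H^*(X/\Pi,(X\sm J)/\Pi;\mathcal{A})$ dies after enlarging $J$ finitely many times.

We want to extend a section of a sphere bundle from $B_0\times X/\Pi\cup B\times(X\sm J)/\Pi$ to $B\times X/\Pi$. Working one cell of $B$ at a time, the successive obstructions lie in groups of the kind just considered. The space $X/\Pi$ is finite-dimensional, so there are finitely many of them. Hence the extension exists after enlarging $J$. Finally, rescale it so that it extends continuously by zero over $\Delta$.
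\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:odd-trivial}]
For any $\pi$-equivariant map $g\colon N\to N$, define a section
\[\gamma_g(p,q):=\tau_{\xi(gp,gq),\,\xi(p,q)}\,\gamma(gp,gq).\]
It vanishes exactly where $g(p)=g(q)$.

A section $s$ that vanishes only on $\Delta$ gives, at each $p\in N$, a germ of an odd map $v\mapsto s(\exp_pv,\exp_p(-v))$. This operation commutes with stabilisation, and it takes $\gamma$ to the identity. If $g$ is a homeomorphism, the odd germ of $\gamma_g$ and the germ $c(Dg)$ both approximate half the transported difference between the nearby points $g(\exp_pv)$ and $g(\exp_p(-v))$. The relative error tends to zero with $v$, so linear interpolation joins the two germs through odd germs. This too commutes with stabilisation. It therefore suffices to contract the family $(\gamma_{H_z})_{z\in D^2}$ to $\gamma$ through sections vanishing only on $\Delta$, in such a way that for $z\in S^1$ the contraction is a stabilisation.

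Put $k_{z,t}(p):=\mu(p,H_z(p),t)$. This is a homotopy from the identity to $H_z$, and for $z\in S^1$ it is the product of a homotopy on $U$ with $\Id_{\R^2}$. It is stationary near the boundary, and it moves points a uniformly bounded distance. So the zeros of all the sections $\gamma_{k_{z,t}}$ lie in one band.

First apply Lemma~\ref{lem:band} for $N=U$, to the family over $S^1\times[0,1]$, relative to the two ends and to the base point of $S^1$. Stabilise the result. Then join it linearly to the original family over a collar of $S^1$ in $D^2$. All zeros still lie in a band, since the interpolation does not change the $\R^2$ component.

Now apply Lemma~\ref{lem:band} for $N=U\times\R^2$, to the family over $D^2\times[0,1]$, relative to its boundary. This gives the required contraction. Outside a band we have not changed anything, so the associated odd germs equal the identity near $\partial M$ throughout.
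\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
By Proposition~\ref{prop:odd-trivial}, the class $DH$ lifts to sections of
\[\fib(P^{\tp}\to P^{\odd})\simeq\fib(\Phi^{\tp}\to\Phi^{\odd}).\]
So it lifts to a class in $\pi_1\Gamma(\Phi^{\tp}(TM))$ whose image in $\pi_1\Gamma(\Phi^{\odd}(TM))$ is zero. The space $\Phi^{\tp}(\R^4)$ is 4-connected and $M$ is a connected 4-manifold. Hence this class is the local class of some $x\in\pi_5\Phi^{\tp}(\R^4)=\pi_5(F_4)$. By Proposition~\ref{prop:doubling}, $\kappa(x)=0$. The images of $x$ and of $Dh$ in $\pi_1\Gamma(F(TM))$ agree by construction.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

Both theorems follow from the next statement.

\begin{proposition}\label{prop:key}
Let $M$ be a compact, connected, orientable, aspherical, smooth 4-manifold. Let $h$ be a loop formed by the Alexander isotopy from the identity to $\theta_M$, followed by a smooth isotopy back to the identity. Then $h$ is not block trivial.
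\end{proposition}

\begin{proof}
Along the smooth part of $h$, the topological derivative deforms canonically to the linear derivative. So the image of $Dh$ in $\pi_1\Gamma(F(TM))$ is, up to sign, the local class of $m(\theta)$.

Suppose $h$ is block trivial. By Theorem~\ref{thm:loops}, this image is also the local class of some $x$ with $\kappa(x)=0$. Then Proposition~\ref{prop:KS}, applied to $x\pm m(\theta)$, gives $\kappa(m(\theta))=0$. This contradicts Theorem~\ref{thm:kappa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\theta_M$ is smoothly isotopic to the identity, and form a loop $h$ as above. Since $M$ is aspherical, the fundamental group of its space of homotopy automorphisms rel.\ boundary is trivial if $\partial M\neq\emptyset$. If $M$ is closed, it is the centre of $\pi_1(M)$~\cite{Got}.

By (C), we can change the smooth isotopy by a loop of diffeomorphisms so that $h$ is null-homotopic through homotopy automorphisms. A null-homotopy is a homotopy equivalence of $M\times D^2$ that restricts to a homeomorphism of the boundary. By (R), the loop $h$ is block trivial. This contradicts Proposition~\ref{prop:key}.
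\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PI}]
The Alexander trick gives a path of topological pseudo-isotopies from the identity to $F_M$, restricting on $M\times\{1\}$ to the Alexander isotopy. If $F_M$ were smoothly trivial, we could complete this path to a loop. Its restriction $h$ to $M\times\{1\}$ is a loop as in Proposition~\ref{prop:key}.

The loop of pseudo-isotopies is a homeomorphism of $M\times[0,1]\times S^1$ that is the identity on $M\times\{0\}\times S^1$. Extending it by the identity over a central disc shows that $h$ is block trivial, a contradiction.
\end{proof}

\begin{remark}
Proposition~\ref{prop:KS} does not use asphericity. With Theorem~\ref{thm:kappa}, it shows that the Alexander isotopy is nontrivial in $\pi_1(\Homeo(M),\Diff(M))$ for \emph{every} compact orientable smooth 4-manifold $M$, since the derivative sends this class to the local class of $m(\theta)$. So whenever $\theta_M$ fails to be exotic, $M$ has a loop of homeomorphisms that is not homotopic to a loop of diffeomorphisms.
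\end{remark}

\section{The disc replacement criterion}\label{sec:DRC}

\subsection{Identifying the diffeomorphism}
The \emph{$(1,2)$-subgroup} of $\pi_0\Diff^+(S^4)\cong\pi_0\Diff(D^4)$ consists of the classes that are pseudo-isotopic to the identity through a Cerf family with critical points of index 1 and 2 only. Gay and Hartman~\cite{GH} proved that it has order at most two. It is generated by Watanabe's theta graph diffeomorphism~\cite{Kos,Gay}. By Gabai and Hartman~\cite{GaHa}, it is also generated by the diffeomorphism $f$ constructed in \cite[Section~7.2]{GGHKP}.

\begin{proposition}
The $(1,2)$-subgroup has order two and is generated by $\theta$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:kappa}, $\theta$ is nontrivial, so it suffices to show that it lies in the subgroup.

The double of the Mazur manifold is obtained by surgery on a framed circle $K\subseteq S^1\times S^2\subseteq S^1\times S^3$. The involution $\tau_W$ is induced by the reflection $s$ in $S^1\times S^2$. Choose an ambient isotopy $\psi_t$ of $S^1\times S^3$ such that $\psi_1$ carries $S^1\times\{\mathrm{pt}\}$, suitably framed, to $K$.

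Then $\psi_1$ identifies the double with $S^4$, and $\theta$ is induced by $\psi_1^{-1}s\psi_1s$. The isotopy $\psi_t^{-1}s\psi_ts$ moves $S^1\times\{\mathrm{pt}\}$ through a loop of framed circles. Attaching a 2-handle to $S^1\times D^4$ along this loop gives the required Cerf family.
\end{proof}

Thus $f$ is not smoothly isotopic to the identity, as conjectured in \cite[Section~7.2]{GGHKP}. As explained there, it follows that Quinn's disc replacement criterion fails, even in the form of \cite[Problem~7.1]{GGHKP}. This confirms the announcement in \cite{GGH}.

\subsection{Open cases}
We have not shown that every aspherical 4-manifold has an exotic diffeomorphism. Conditions (R) and (C) were used only to make one loop block trivial, and we do not know whether they can be removed from Theorem~\ref{thm:main}. We have also not treated nonorientable manifolds. Asphericity cannot simply be dropped, since $\theta$ becomes smoothly trivial after stabilisation.

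\begin{problem}
Determine the compact smooth 4-manifolds $M$ for which $\theta_M$ is exotic. In particular, is $\theta_M$ exotic for every aspherical $M$?
\end{problem}

\end{document}
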